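\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{repmarkov}{Theorem \ref{thm:markov}}
\newtheorem*{repshort}{Theorem \ref{thm:short}}
\newtheorem*{repraise}{Theorem \ref{thm:raise}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RCD}{\mathrm{RCD}}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Markov Convexity and Quantitative Nonbranching under Lower Ricci Curvature Bounds}
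\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that complete $N$-dimensional Riemannian manifolds of nonnegative Ricci curvature, and more generally all $\RCD(0,N)$ spaces, are Markov $2$-convex with constant $O(N^2)$. Bounded subsets of $\RCD(K,N)$ spaces are Markov $2$-convex as well. The exponent is optimal, and no noncollapsing is assumed. This extends a theorem of Austin and Naor from sectional to Ricci curvature. The proof gives a quantitative form, with the optimal exponent, of Deng's theorem that geodesics in these spaces do not branch. It also gives Mather's shortening lemma at interior times with only a lower bound on Ricci curvature. It follows that no Ricci limit space contains a biLipschitz copy of the Laakso space. Finally, we show that in every metric space Markov $p$-convexity implies Markov $q$-convexity for $q>p$, which answers a question recorded by Ostrovskii.
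\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Markov convexity was introduced by Lee, Naor, and Peres \cite{LNP} as a metric substitute for uniform convexity. Mendel and Naor \cite{MN} proved that, for $p\geq2$, a Banach space is Markov $p$-convex exactly when it has an equivalent norm whose modulus of convexity is of power type $p$. The invariant compares the energy of a random path with the amount by which the path spreads out, summed over all scales.

\begin{definition}[\cite{LNP}, \cite{MN}] \label{def:markov}
Let $(Y,d)$ be a metric space and $p>0$. Consider processes $Z_t=f(\omega_t)$, where $(\omega_t)_{t\in\Z}$ is a Markov chain and $f$ maps its state space to $Y$. For $r\in\Z$, let $\tilde Z_t(r)$ be the image under $f$ of a second copy of the chain that coincides with the first through time $r$ and then runs independently. The \emph{Markov $p$-convexity constant} $\Pi_p(Y)$ is the least $\Pi\in[0,\infty]$ such that every such process satisfies
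\[
\sum_{k=0}^\infty\sum_{t\in\Z}\frac{\E\, d(Z_t,\tilde Z_t(t-2^k))^p}{2^{kp}}\leq \Pi^p\sum_{t\in\Z}\E\, d(Z_{t-1},Z_t)^p .
\]
We call $Y$ \emph{Markov $p$-convex} if $\Pi_p(Y)<\infty$.
\end{definition}

If $Y$ embeds into $X$ with biLipschitz distortion $L$, then $\Pi_p(Y)\leq L\Pi_p(X)$. An upper bound on $\Pi_p(X)$ therefore restricts all subsets of $X$, including those of measure zero.

Outside Banach spaces, two geometric sources of Markov convexity are known. One is nilpotent groups. Li \cite{Li} showed that the Heisenberg group is Markov $p$-convex precisely for $p\geq4$, and Gartland \cite{Ga} showed that Carnot groups of step $r$ are Markov $2r$-convex. The other is sectional curvature.

\begin{theorem}[Austin--Naor; see \cite{ANN} and \cite{BG}] \label{thm:AN}
Alexandrov spaces of nonnegative curvature are Markov $2$-convex.
\end{theorem}

These upper bounds all come from a four-point inequality, the \emph{fork inequality} of \cite{MN}. It says that two almost geodesics with a common first half must end close to each other.

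Our subject is whether Theorem \ref{thm:AN} remains true for Ricci curvature. As far as we know, this has been open for every exponent $p$, even for smooth manifolds. The proof of Theorem \ref{thm:AN} cannot be reused, because the fork inequality behind it characterizes nonnegative Alexandrov curvature among geodesic spaces \cite{BG}. In fact, even the qualitative statement that geodesics in Ricci limit spaces do not branch was a long-standing problem. Colding and Naber \cite{CN} controlled the distance between \emph{most} pairs of geodesics near the interior of a given one. Building on their work and on that of Bru\`e and Semola \cite{BS}, Deng proved the following.

\begin{theorem}[\cite{De}] \label{thm:Deng}
Geodesics in an $\RCD(K,N)$ space with $N<\infty$ do not branch.
\end{theorem}

The class $\RCD(K,N)$ contains all complete Riemannian manifolds of dimension at most $N$ and Ricci curvature at least $K$, together with their measured Gromov--Hausdorff limits. To obtain Markov $2$-convexity one needs much more than Theorem \ref{thm:Deng}. The estimate must hold for every pair of curves, it must allow curves that are only nearly minimizing, and its error term must be of the same order as in Euclidean space.

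\subsection{Summary of Results}
Throughout, $K\in\R$, $1\leq N<\infty$, and $\kappa:=\max(-K,0)$. When a diameter bound $D$ is given, we write
\[
M:=N+\kappa D^2 .
\]
Thus $M=N$ if $K\geq0$. Our main result is the following.

\begin{repmarkov}
Every $\RCD(0,N)$ space $X$ satisfies $\Pi_2(X)\leq2^{12}N^2$. Every subset $Y$ of diameter at most $D$ of an $\RCD(K,N)$ space satisfies $\Pi_2(Y)\leq 2^{12}M^2$.
\end{repmarkov}

The exponent cannot be lowered, since $\R^2$ is not Markov $p$-convex for any $p<2$ (this is the step one case of the lower bound in \cite{Ga}). The curvature hypothesis cannot be weakened to the measure contraction property: the Heisenberg group satisfies $\mathrm{MCP}(0,5)$ \cite{Ju} and is not Markov $2$-convex.

The inequality behind Theorem \ref{thm:markov} also controls pairs of curves. For an absolutely continuous curve $\gamma:[0,1]\to X$, let $\mathcal E(\gamma):=\int_0^1|\dot\gamma_t|^2dt$. The \emph{defect} of two curves of finite energy is
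\[
\delta(\gamma,\eta):=\mathcal E(\gamma)+\mathcal E(\eta)-\min\big\{d(\gamma_0,\gamma_1)^2+d(\eta_0,\eta_1)^2,\ d(\gamma_0,\eta_1)^2+d(\eta_0,\gamma_1)^2\big\}.
\]
This is the energy that could be saved by joining the two initial points to the two terminal points in the best way.

\begin{repshort}
Let $\gamma,\eta$ be curves of finite energy in a subset of diameter at most $D$ of an $\RCD(K,N)$ space, and let $A:=2^9M^2\ln(2^8M)$. For all $0<\tau\leq\frac12$ and $t,t'\in[\tau,1-\tau]$,
\[
d(\gamma_{t'},\eta_{t'})\leq\tau^{-A}\Big(d(\gamma_t,\eta_t)+\sqrt{\delta(\gamma,\eta)}\Big).
\]
\end{repshort}

Two geodesics with the same initial point have defect zero. Hence Theorem \ref{thm:short} contains Theorem \ref{thm:Deng}, which we do not use. The square root is optimal and the restriction to interior times is necessary; see Remark \ref{rmk:sharp}.

To pass from the exponent $2$ to larger exponents, we prove a fact about arbitrary metric spaces. Its validity is listed as unknown in Ostrovskii's survey \cite{OsSurvey}.

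\begin{repraise}
Every Markov $p$-convex metric space is Markov $q$-convex for all $q>p$. In particular, $\RCD(0,N)$ spaces are Markov $q$-convex for all $q\geq2$.
\end{repraise}

We turn to consequences. Mather's shortening lemma (\cite{Ma}, \cite[Chapter 8]{Vi}) says that, on a compact smooth manifold, two trajectories of an optimal transport that are close at one intermediate time are comparably close at all times. Villani \cite[Open Problem 8.21]{Vi} asked for a version in Alexandrov spaces. In that setting one can use the contraction of gradient flows of semiconcave functions, as in \cite{Pe}. A Ricci bound gives no semiconcavity, but at interior times it is enough.

\begin{corollary}
Let $(\mu_t)_{t\in[0,1]}$ be a $W_2$-geodesic of probability measures on an $\RCD(K,N)$ space, all supported in a set of diameter at most $D$. For $t,t'\in[\tau,1-\tau]$, there is an optimal transport map from $\mu_t$ to $\mu_{t'}$ that is a bijection $\supp\mu_t\to\supp\mu_{t'}$. Both it and its inverse are $\tau^{-A}$-Lipschitz.
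\end{corollary}

\begin{proof}
There is a probability measure $\pi$ on geodesics under which $\gamma_t$ has law $\mu_t$ and each pair $(\gamma_t,\gamma_{t'})$ is an optimal coupling \cite[Chapter 7]{Vi}. The space is proper, so $\supp\pi$ is compact and its image under $\gamma\mapsto\gamma_t$ is $\supp\mu_t$. By cyclical monotonicity, any two curves in $\supp\pi$ have defect zero. Theorem \ref{thm:short} shows that $\gamma_t\mapsto\gamma_{t'}$ is well defined and has the stated properties.
\end{proof}

No absolute continuity is assumed here, so the measures may live on the singular set. The next two corollaries likewise allow embeddings into the singular set.

\begin{corollary}
No $\RCD(K,N)$ space contains a biLipschitz copy of the Laakso space, or of any thick family of geodesics in the sense of \cite{OsThick}. Every embedding of the $n$th Laakso graph into an $\RCD(0,N)$ space has distortion at least $c\sqrt n/N^2$, where $c>0$ is universal.
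\end{corollary}

\begin{proof}
The union of a thick family is bounded and is not Markov $2$-convex \cite[Theorem 1.5]{OsThick}. The $n$th Laakso graph has Markov $2$-convexity constant at least a universal multiple of $\sqrt n$ \cite[Section 3]{MN}, and the Laakso space is a bounded space containing rescaled copies of all these graphs. Now apply Theorem \ref{thm:markov}.
\end{proof}

Huang and Sun \cite{HS} showed that nonabelian nilpotent Lie groups do not embed quasi-isometrically into $\RCD(0,N)$ spaces. For many groups we obtain a rate.

\begin{corollary}
Let $\Gamma$ be a lattice, with a word metric, in a Carnot group of step $r\geq2$ that is free, is a jet space group, or has $r\leq3$. For large $R$, every embedding of the ball $B_\Gamma(R)$ into an $\RCD(0,N)$ space has distortion at least
\[
\frac{c_\Gamma}{N^2}\cdot\frac{(\ln R)^{\frac12-\frac1{2r}}}{(\ln\ln R)^{\frac12+\frac1{2r}}}.
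\]
\end{corollary}

\begin{proof}
By \cite[Section 1.2]{Ga}, $\Pi_2(B_\Gamma(R))$ is at least a constant multiple of the second factor. Compare this with Theorem \ref{thm:markov}.
\end{proof}

We have no reason to think that our dependence on the dimension is sharp.

\begin{question}
What is the order of growth in $N$ of the supremum of $\Pi_2(X)$ over $\RCD(0,N)$ spaces $X$?
\end{question}

\section{Discussion of Proof Methods}
This section is informal, and the proofs do not depend on it.

\subsection{Discussion of Theorems \ref{thm:short} and \ref{thm:markov}}
The classical shortening argument takes two curves that meet with different velocities and saves energy by rounding the corners. Under a Ricci bound, one cannot compare the velocities of curves that only come close. We therefore replace each point of each curve by the heat kernel at a fixed time $s$ based at that point. This produces two moving densities $\rho_t$ and $\sigma_t$, whose velocities can be compared wherever they overlap.

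Take $K=0$. By the Bakry--\'Emery estimate, the densities move no faster than the curves. Turning the heat flow on near the start and off near the end costs energy of order $Ns$. Near optimality of the curves then forces the two velocity fields to agree on the overlap, up to a squared error of order $\delta+Ns$.

We measure the overlap by $\int\rho_t\sigma_t/(\rho_t+\sigma_t)\,d\m$. The integrand is homogeneous of degree one, so the integral does not change when both densities are carried by the same vector field, however irregular that field is. Only the difference of the velocities matters, and its effect is bounded using the Fisher information, which is of order $N/s$. If $s$ is a large multiple of $\delta$, the powers of $s$ cancel. The overlap then survives for a length of time that depends only on $N$, and during that time the curves stay within distance $O(\sqrt{Ns})$.

Smoothing by the heat flow for a time equal to the square of the relevant distance is an idea of Colding and Naber \cite{CN}, who apply it to distance functions. We need neither their Hessian estimates nor the existence of a flow. We run the argument in dual form, as in the proof of Kuwada's lemma (\cite{GKO}, \cite{AGS1}), by testing against a solution of the Hamilton--Jacobi equation. The new step is to perturb the test function differently for the two densities.

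The outcome is an inequality for eight points, Lemma \ref{lem:eight}. It bounds the opening of a fork at an interior time and not at its tips. This is enough for a version of the telescoping argument of \cite{MN}.

\subsection{Discussion of Theorem \ref{thm:raise}}
This is an extrapolation argument in the style of Calder\'on--Zygmund and Burkholder--Gundy. In a general metric space the small steps of a path cannot be subtracted from it. Instead, we feed the steps larger than a threshold into a queue and apply Markov $p$-convexity separately to each busy period. The remainder is controlled by a maximal function, and we integrate over the threshold.

\section{Preliminaries}
\subsection{Calculus on $\RCD$ Spaces}
We refer to \cite{AGS2}, \cite{AGMR}, and \cite{EKS} for the definition and basic theory. Let $(X,d,\m)$ be an $\RCD(K,N)$ space with $\supp\m=X$. It is also an $\RCD(-\kappa,N)$ space. It is proper and geodesic, and the measure of balls grows at most exponentially with the radius. Geodesics are always minimizing and of constant speed. Fix a point $o\in X$.

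For a locally Lipschitz function $f$, let $\lip f(x):=\limsup_{y\to x}|f(y)-f(x)|/d(x,y)$, and let $|\nabla f|$ be the minimal weak upper gradient. Then $|\nabla f|\leq\lip f$ almost everywhere, and $|\nabla f|=|\nabla g|$ almost everywhere on $\{f=g\}$. Moreover, $|\nabla f|^2=\langle\nabla f,\nabla f\rangle$ for a symmetric bilinear pairing, defined almost everywhere, that obeys the Leibniz and chain rules. We write $W_2$ for the quadratic Wasserstein distance.

We often use the following form of the Cauchy--Schwarz inequality:
\begin{equation} \label{eq:CS}
\frac{(\alpha+\beta)^2}{a+b}\leq\frac{\alpha^2}{a}+\frac{\beta^2}{b}\qquad(a,b>0).
\end{equation}

\subsection{The Heat Kernel}
Let $P_s=e^{s\Delta}$ be the heat semigroup and $p_s$ its kernel, so that $P_sf(x)=\int f\,p_s(x,\cdot)\,d\m$ for every $x$. Let $\mu_s^x:=p_s(x,\cdot)\m$, a probability measure, and let $\mu_0^x$ be the point mass at $x$. We use the following known estimates.

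\begin{theorem} \label{thm:heat}
Let $s>0$ and $\lambda:=e^{2\kappa s}$.
\begin{enumerate}
\item \label{heat1} \textup{(\cite{JLZ})} The kernel $p_s$ is symmetric, positive, and locally Lipschitz. For each bounded $B\subseteq X$ there are $C,c>0$ such that, for all $x,x'\in B$ and $z\in X$,
\[
p_s(x,z)\leq Ce^{-cd(o,z)^2},\qquad|p_s(x,z)-p_s(x',z)|\leq Ce^{-cd(o,z)^2}d(x,x').
\]
\item \label{heat2} \textup{(\cite[Section 6]{AGS2}, \cite{AGMR})} If $f$ is Lipschitz with bounded support, then $\lip(P_sf)(x)^2\leq\lambda P_s(|\nabla f|^2)(x)$ for every $x\in X$.
\item \label{heat3} \textup{(\cite[Section 6]{AGS2}, \cite{AGMR})} If $|f|\leq1$, then $P_sf$ is Lipschitz with constant $\sqrt{\lambda/(2s)}$.
\item \label{heat4} \textup{(\cite{EKS})} For $x,y\in X$ and $0\leq t\leq s$,
\[
W_2(\mu_s^x,\mu_t^y)^2\leq\lambda\big(d(x,y)^2+2N(\sqrt s-\sqrt t)^2\big).
\]
\end{enumerate}
\end{theorem}

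Item (\ref{heat1}) is a weak form of the Gaussian bounds for the kernel and its gradient. Its constants serve only to justify limits. In the space-time contraction estimate of \cite{EKS}, the two terms in (\ref{heat4}) carry the factors $e^{\kappa r}$ and $(e^{\kappa r}-1)/(\kappa r)$, where $r=\frac23(s+\sqrt{st}+t)\leq 2s$. Both factors are at most $\lambda$.

\begin{lemma} \label{lem:moment}
For all $x,y\in X$,
\begin{align}
\int d(y,\cdot)^2\,d\mu_s^x&\leq\lambda\big(d(x,y)^2+2Ns\big), \label{eq:moment}\\
\int\frac{|\nabla p_s(x,\cdot)|^2}{p_s(x,\cdot)}\,d\m&\leq\frac{\lambda N}{2s}. \label{eq:fisher}
\end{align}
\end{lemma}

\begin{proof}
The first inequality is Theorem \ref{thm:heat}(\ref{heat4}) with $t=0$. Taking $y=x$ and $t\uparrow s$ instead shows that the squared $W_2$-speed of $s\mapsto\mu_s^x$ is at most $\lambda N/(2s)$. For almost every $s$, this squared speed equals the Fisher information on the left side of \eqref{eq:fisher} (\cite{AGS1}, \cite{AGMR}). Fisher information is lower semicontinuous in $L^1$, and $s\mapsto p_s(x,\cdot)$ is continuous in $L^1$. Hence \eqref{eq:fisher} holds for every $s>0$.
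\end{proof}

\begin{lemma} \label{lem:velocity}
Let $\gamma$ be a geodesic of speed $u$, defined on a compact interval, and let $\rho_t:=p_s(\gamma_t,\cdot)$. For almost every $t$, the derivative $\dot\rho_t(z)$ exists for almost every $z$, and
\[
\int f\dot\rho_t\,d\m\leq\frac{\lambda u^2}{2}+\frac12\int|\nabla f|^2\rho_t\,d\m
\]
for every locally Lipschitz $f$ of at most quadratic growth.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:heat}(\ref{heat1}), $t\mapsto\rho_t(z)$ is Lipschitz with constant $Cue^{-cd(o,z)^2}$. By Fubini's theorem, for almost every $t$ it is differentiable at $t$ for almost every $z$. Fix such a $t$. If $f$ has bounded support, then dominated convergence and Theorem \ref{thm:heat}(\ref{heat2}) give
\[
\int f\dot\rho_t\,d\m=\frac{d}{dt}P_sf(\gamma_t)\leq u\Big(\lambda\int|\nabla f|^2\rho_t\,d\m\Big)^{1/2}.
\]
For general $f$, apply this to $\chi_Rf$, where $\chi_R:X\to[0,1]$ is $1$-Lipschitz, has bounded support, and equals $1$ on $B(o,R)$. We have $|\nabla(\chi_Rf)|\leq|\nabla f|+|f|\one_{X\setminus B(o,R)}$, and both $f\dot\rho_t$ and $f^2\rho_t$ are integrable. Letting $R\to\infty$ gives the same upper bound on $\int f\dot\rho_t\,d\m$. Finish with the inequality $\alpha\beta\leq(\alpha^2+\beta^2)/2$.
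\end{proof}

\section{Quantitative Nonbranching}
In this section $(X,d,\m)$ is an $\RCD(K,N)$ space, and $\lambda$ always denotes $e^{2\kappa s}$.

\subsection{Overlap of Heat Kernels}
\begin{definition}
For $\rho,\sigma>0$ let $\Phi(\rho,\sigma):=\rho\sigma/(\rho+\sigma)$. The \emph{overlap} of $x,y\in X$ at time $s>0$ is
\[
O_s(x,y):=\int\Phi\big(p_s(x,z),p_s(y,z)\big)\,d\m(z).
\]
\end{definition}

Taking $a=1/\rho$ and $b=1/\sigma$ in \eqref{eq:CS} gives
\begin{equation} \label{eq:Phi}
\Phi(\rho,\sigma)(\alpha+\beta)^2\leq\rho\alpha^2+\sigma\beta^2 .
\end{equation}

\begin{lemma} \label{lem:overlap}
For all $x,y\in X$ and $s>0$,
\[
O_s(x,y)\geq\frac12-\frac14\sqrt{\frac{\lambda}{2s}}\,d(x,y)\qquad\text{and}\qquad O_s(x,y)\,d(x,y)^2\leq4\lambda Ns .
\]
\end{lemma}

\begin{proof}
Let $\rho=p_s(x,\cdot)$ and $\sigma=p_s(y,\cdot)$. Then
\[
4\Phi(\rho,\sigma)=\rho+\sigma-\frac{(\rho-\sigma)^2}{\rho+\sigma}\geq\rho+\sigma-|\rho-\sigma| .
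\]
Theorem \ref{thm:heat}(\ref{heat3}), applied to the sign of $\rho-\sigma$, gives $\int|\rho-\sigma|\,d\m\leq\sqrt{\lambda/(2s)}\,d(x,y)$. This proves the first inequality. For the second, the triangle inequality and \eqref{eq:Phi} give
\[
\Phi(\rho,\sigma)\,d(x,y)^2\leq\rho\,d(x,\cdot)^2+\sigma\,d(y,\cdot)^2.
\]
Integrate and use \eqref{eq:moment}.
\end{proof}

We next bound the change in overlap along two polygonal paths.

\begin{definition} \label{def:config}
A \emph{configuration} consists of points $x_0,x_1,x_2,x_3,y_0,y_1,y_2,y_3\in X$ and durations $a,\ell,b>0$. With $T:=a+\ell+b$, its \emph{energy}, \emph{optimal cost}, and \emph{defect} are
\begin{align*}
E&:=\frac{d(x_0,x_1)^2+d(y_0,y_1)^2}{a}+\frac{d(x_1,x_2)^2+d(y_1,y_2)^2}{\ell}+\frac{d(x_2,x_3)^2+d(y_2,y_3)^2}{b},\\
W&:=\frac1T\min\big\{d(x_0,x_3)^2+d(y_0,y_3)^2,\ d(x_0,y_3)^2+d(y_0,x_3)^2\big\},\\
\delta&:=E-W.
\end{align*}
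By \eqref{eq:CS}, $\delta\geq0$.
\end{definition}

\begin{lemma} \label{lem:main}
For every configuration and every $s>0$,
\[
\big(O_s(x_1,y_1)-O_s(x_2,y_2)\big)^2\leq\frac{\lambda N\ell}{4s}\left(\lambda E-W+4\lambda Ns\Big(\frac1a+\frac1b\Big)\right).
\]
\end{lemma}

\begin{proof}
\underline{The potential}. Choose $c\in\R$ between the values of $\big(d(y_0,z)^2-d(x_0,z)^2\big)/(2T)$ at $z=x_3$ and at $z=y_3$. For $t>0$, define
\[
h_t(z):=\min\left\{c+\frac{d(x_0,z)^2}{2t},\ \frac{d(y_0,z)^2}{2t}\right\}.
\]
When $t=T$, the first entry attains the minimum at one of $x_3,y_3$, and the second entry attains it at the other. Therefore
\begin{equation} \label{eq:dual}
h_T(x_3)+h_T(y_3)\geq c+\frac W2 .
\end{equation}
The triangle inequality and \eqref{eq:CS} give
\begin{equation} \label{eq:semigroup}
h_T(w)\leq h_{a+\ell}(z)+\frac{d(z,w)^2}{2b}\qquad(z,w\in X).
\end{equation}
Consider the set where the first entry attains the minimum. There the time derivative $\dot h_t(z)$ equals $-d(x_0,z)^2/(2t^2)$ whenever it exists, and $|\nabla h_t|(z)\leq d(x_0,z)/t$ for almost every $z$. The same holds for the second entry with $y_0$ in place of $x_0$. Hence, for almost every $t$,
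\begin{equation} \label{eq:HJ}
\dot h_t+\tfrac12|\nabla h_t|^2\leq0\qquad\m\text{-almost everywhere}.
\end{equation}

\underline{The functional}. Let $\gamma,\eta:[a,a+\ell]\to X$ be geodesics from $x_1$ to $x_2$ and from $y_1$ to $y_2$. Their speeds are $u=d(x_1,x_2)/\ell$ and $v=d(y_1,y_2)/\ell$. Put $\rho_t:=p_s(\gamma_t,\cdot)$ and $\sigma_t:=p_s(\eta_t,\cdot)$. Fix $\eps\in\R$ and define
\[
S(t):=\int\Big(h_t(\rho_t+\sigma_t)-\eps\,\Phi(\rho_t,\sigma_t)\Big)d\m,\qquad t\in[a,a+\ell].
\]
We now omit the subscript $t$. Let $\theta:=\sigma/(\rho+\sigma)$, a locally Lipschitz function on $X$ with values in $(0,1)$. Then
\begin{equation} \label{eq:theta}
\partial_\rho\Phi=\theta^2,\qquad\partial_\sigma\Phi=(1-\theta)^2,\qquad\theta\rho=(1-\theta)\sigma=\Phi(\rho,\sigma).
\end{equation}
By Theorem \ref{thm:heat}(\ref{heat1}), the integrand of $S$ is Lipschitz in $t$, with a constant that is an integrable function of $z$. So $S$ is Lipschitz, and for almost every $t$,
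\[
S'=\int\big(\dot h\,(\rho+\sigma)+f\dot\rho+g\dot\sigma\big)\,d\m,\qquad\text{where}\quad f:=h-\eps\theta^2,\quad g:=h-\eps(1-\theta)^2.
\]
Lemma \ref{lem:velocity} applies to $f$ and $g$, and yields
\begin{equation} \label{eq:Sprime}
S'\leq\frac{\lambda(u^2+v^2)}{2}+\int\dot h\,(\rho+\sigma)\,d\m+\frac12\int\big(|\nabla f|^2\rho+|\nabla g|^2\sigma\big)\,d\m .
\end{equation}
Expand the last integrand. By \eqref{eq:theta}, the terms linear in $\eps$ cancel:
\begin{align*}
|\nabla f|^2\rho+|\nabla g|^2\sigma
&=|\nabla h|^2(\rho+\sigma)-4\eps\langle\nabla h,\nabla\theta\rangle\big(\theta\rho-(1-\theta)\sigma\big)+4\eps^2|\nabla\theta|^2\big(\theta^2\rho+(1-\theta)^2\sigma\big)\\
&=|\nabla h|^2(\rho+\sigma)+4\eps^2\,\Phi(\rho,\sigma)|\nabla\theta|^2 .
\end{align*}
By the chain rule, $|\nabla\theta|\leq\theta(1-\theta)\big(|\nabla\rho|/\rho+|\nabla\sigma|/\sigma\big)$. Since $\theta(1-\theta)\leq\frac14$,
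\[
\int4\Phi(\rho,\sigma)|\nabla\theta|^2\,d\m\overset{\eqref{eq:Phi}}{\leq}\frac14\int\left(\frac{|\nabla\rho|^2}{\rho}+\frac{|\nabla\sigma|^2}{\sigma}\right)d\m\overset{\eqref{eq:fisher}}{\leq}\frac{\lambda N}{4s}.
\]
Insert these two displays into \eqref{eq:Sprime}, use \eqref{eq:HJ}, and integrate in $t$. The result is
\begin{equation} \label{eq:Supper}
S(a+\ell)-S(a)\leq\lambda\,\frac{d(x_1,x_2)^2+d(y_1,y_2)^2}{2\ell}+\eps^2\,\frac{\lambda N\ell}{8s}.
\end{equation}

\underline{The endpoints}. Bound $h_a$ by its first entry when integrating against $\rho_a$, and by its second entry when integrating against $\sigma_a$. By \eqref{eq:moment},
\[
S(a)\leq c+\lambda\,\frac{d(x_0,x_1)^2+d(y_0,y_1)^2+4Ns}{2a}-\eps\,O_s(x_1,y_1).
\]
Next, integrate \eqref{eq:semigroup} in $z$ against $\rho_{a+\ell}$ with $w=x_3$, and against $\sigma_{a+\ell}$ with $w=y_3$. By \eqref{eq:dual} and \eqref{eq:moment},
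\[
S(a+\ell)\geq c+\frac W2-\lambda\,\frac{d(x_2,x_3)^2+d(y_2,y_3)^2+4Ns}{2b}-\eps\,O_s(x_2,y_2).
\]
Combining these bounds with \eqref{eq:Supper} gives
\[
\eps\big(O_s(x_1,y_1)-O_s(x_2,y_2)\big)\leq\frac{\lambda E-W}{2}+2\lambda Ns\Big(\frac1a+\frac1b\Big)+\eps^2\,\frac{\lambda N\ell}{8s}.
\]
This holds for every real $\eps$, so the discriminant of the quadratic is nonpositive. That is the claimed inequality.
\end{proof}

\subsection{An Eight-Point Inequality}
Choosing $s$ appropriately removes all reference to the heat flow.

\begin{lemma} \label{lem:eight}
Suppose that the points of a configuration lie in a set of diameter at most $D$, and that $\min(a,b)\geq2^8M^2\ell$. Then
\[
d(x_2,y_2)^2\leq2^8M\,d(x_1,y_1)^2+2^{11}M^2\ell\,\delta .
\]
\end{lemma}

\begin{proof}
It suffices to show that $d(x_2,y_2)^2\leq64Ms$ whenever
\[
s>4d(x_1,y_1)^2+32N\ell\delta.
\]
If $\kappa s>\frac14$, then $d(x_2,y_2)^2\leq D^2\leq4\kappa D^2s\leq4Ms$. So assume that $\kappa s\leq\frac14$. Then $\lambda\leq2$ and $\lambda-1\leq4\kappa s$.

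Let $L:=2^8M^2\ell$. Since $T\geq2L$, we have $W\leq D^2/L$, and so
\[
\lambda E-W=\lambda\delta+(\lambda-1)W\leq2\delta+\frac{4\kappa sD^2}{L}.
\]
Lemma \ref{lem:main} now gives
\[
\big(O_s(x_1,y_1)-O_s(x_2,y_2)\big)^2\leq\frac{N\ell}{2s}\left(2\delta+\frac{4\kappa sD^2+16Ns}{L}\right)\leq\frac{N\ell\delta}{s}+\frac{8M^2\ell}{L}\leq\frac1{16}.
\]
By the first part of Lemma \ref{lem:overlap}, $O_s(x_1,y_1)\geq\frac12-d(x_1,y_1)/(4\sqrt s)\geq\frac38$. Hence $O_s(x_2,y_2)\geq\frac18$. By the second part, $d(x_2,y_2)^2\leq32\lambda Ns\leq64Ms$.
\end{proof}

\begin{theorem} \label{thm:short}
Let $\gamma,\eta$ be curves of finite energy in a subset of diameter at most $D$ of an $\RCD(K,N)$ space, and let $A:=2^9M^2\ln(2^8M)$. For all $0<\tau\leq\frac12$ and $t,t'\in[\tau,1-\tau]$,
\[
d(\gamma_{t'},\eta_{t'})\leq\tau^{-A}\Big(d(\gamma_t,\eta_t)+\sqrt{\delta(\gamma,\eta)}\Big).
\]
\end{theorem}

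\begin{proof}
Let $G(t):=d(\gamma_t,\eta_t)^2+\delta(\gamma,\eta)$. Call two times $t<t'$ in $(0,1)$ \emph{adjacent} if
\[
2^8M^2(t'-t)\leq\min(t,1-t').
\]
Given adjacent times, evaluate both curves at $0,t,t',1$. This gives a configuration with $a=t$, $\ell=t'-t$, and $b=1-t'$. By Cauchy--Schwarz its energy is at most $\mathcal E(\gamma)+\mathcal E(\eta)$, so its defect is at most $\delta(\gamma,\eta)$. Since $2^{11}M^2\ell\leq8$, Lemma \ref{lem:eight} gives $G(t')\leq2^8M\,G(t)$. Reversing both curves preserves the defect, so also $G(t)\leq2^8M\,G(t')$.

Times $t<t'\leq\frac12$ are adjacent if $t'/t\leq1+2^{-8}M^{-2}$, and $\ln(1+2^{-8}M^{-2})\geq2^{-9}M^{-2}$. Thus any two times in $[\tau,\frac12]$ are linked by at most
\[
2^9M^2\ln\frac1{2\tau}+1\leq2^9M^2\ln\frac1\tau
\]
steps between adjacent times. The same is true in $[\frac12,1-\tau]$. Therefore, for all $t,t'\in[\tau,1-\tau]$,
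\[
G(t')\leq(2^8M)^{2^{10}M^2\ln(1/\tau)}\,G(t)=\tau^{-2A}G(t).
\]
Take square roots.
\end{proof}

\begin{remark} \label{rmk:sharp}
The square root cannot be replaced by a higher power of the defect. In $\R^2$, let $\gamma_t=(t,0)$ and $\eta_t=(t,\phi(t))$, where $\phi$ is piecewise linear with values $0,0,r,0$ at $0,\frac13,\frac23,1$. The curves agree at time $\frac13$, are at distance $r$ at time $\frac23$, and have defect $6r^2$.

The estimate does not extend to $t'=0$, with any constant. For $\alpha>0$, the completion of $\big((0,\infty)\times\R,\ dr^2+r^{-2\alpha}dy^2\big)$, with a suitable measure, is an $\RCD(0,N)$ space for large $N$ (\cite{PW}, \cite{DHPW}). The geodesics $\gamma_t=(t,0)$ and $\eta_t=(t,\eps)$ have defect zero, because $r$ is $1$-Lipschitz. Their distance is at most $2^\alpha\eps$ at time $\frac12$. By scaling, it is a fixed positive multiple of $\eps^{1/(1+\alpha)}$ at time $0$.
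\end{remark}

\section{Upper Bounds on Markov Convexity}
\subsection{The Exponent Two}
For a process $Z$ as in Definition \ref{def:markov} and an integer $n\geq1$, let
\[
F(n):=\frac1n\sum_{t\in\Z}\E\,d(Z_t,Z_{t+n})^2 .
\]
The next lemma is the telescoping estimate that we need. It holds in any metric space.

\begin{lemma} \label{lem:telescope}
If $F(1)<\infty$, then for every integer $j\geq1$,
\[
\sum_{k=0}^\infty2^{-k}\Big(F(2^{k+j})+F(2^k)+F(2^{k+j}-2^k)-F(2^{k+j+1})\Big)\leq2^{j+2}F(1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:CS}, $F$ is subadditive. Hence all terms are finite and nonnegative, and $e_k:=2^{-k}F(2^k)$ is nonincreasing. Subadditivity also gives $F(2^{k+j}-2^k)\leq\sum_{i=0}^{j-1}F(2^{k+i})$. Since $2^{j+1}=1+\sum_{i=0}^j2^i$, the $k$th term of the series is at most
\[
(e_k-e_{k+j+1})+\sum_{i=0}^j2^i(e_{k+i}-e_{k+j+1}).
\]
For $0\leq i\leq j$ we have $\sum_k(e_{k+i}-e_{k+j+1})\leq(j+1-i)e_0$. So the series is at most
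\[
\Big(j+1+\sum_{i=0}^j2^i(j+1-i)\Big)e_0=(2^{j+2}-2)F(1).\qedhere
\]
\end{proof}

\begin{theorem} \label{thm:markov}
Every $\RCD(0,N)$ space $X$ satisfies $\Pi_2(X)\leq2^{12}N^2$. Every subset $Y$ of diameter at most $D$ of an $\RCD(K,N)$ space satisfies $\Pi_2(Y)\leq 2^{12}M^2$.
\end{theorem}

\begin{proof}
When $K=0$, Lemma \ref{lem:eight} holds with $M=N$ whatever the diameter is. We may therefore treat both assertions together. Let $Z$ be a process as in Definition \ref{def:markov}, and assume, as we may, that $F(1)<\infty$. Choose the integer $j$ with $2^9M^2\leq2^j<2^{10}M^2$.

Fix $k\geq0$ and $t\in\Z$, and set
\[
\ell:=2^k,\qquad a:=2^{k+j},\qquad b:=2^{k+j}-2^k .
\]
Then $\min(a,b)\geq2^8M^2\ell$ and $T=2^{k+j+1}$. Write $\tilde Z$ for $\tilde Z(t-\ell)$, and consider the configuration
\[
x_0=y_0=Z_{t-\ell-a},\quad x_1=y_1=Z_{t-\ell},\quad(x_2,y_2)=(Z_t,\tilde Z_t),\quad(x_3,y_3)=(Z_{t+b},\tilde Z_{t+b}).
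\]
Let $\delta_{k,t}$ be its defect. Lemma \ref{lem:eight} gives
\[
\frac{d(Z_t,\tilde Z_t(t-2^k))^2}{2^{2k}}\leq2^{11}M^2\,\frac{\delta_{k,t}}{2^k}.
\]
Because $x_0=y_0$, the two entries in the minimum defining $W$ coincide. Also, $\tilde Z$ has the same law as $Z$. Therefore
\[
\sum_{t\in\Z}\E\,\delta_{k,t}=2\big(F(a)+F(\ell)+F(b)-F(T)\big).
\]
Summing over $k$ and applying Lemma \ref{lem:telescope}, we obtain
\[
\sum_{k=0}^\infty\sum_{t\in\Z}\frac{\E\,d(Z_t,\tilde Z_t(t-2^k))^2}{2^{2k}}\leq2^{12}M^2\cdot2^{j+2}F(1)\leq2^{24}M^4F(1).\qedhere
\]
\end{proof}

\subsection{Raising the Exponent}
In this subsection $(Y,d)$ is an arbitrary metric space. For a process $Z$ as in Definition \ref{def:markov}, write
\[
\xi_t:=d(Z_{t-1},Z_t),\qquad V_{r,k}:=2^{-k}d\big(Z_{r+2^k},\tilde Z_{r+2^k}(r)\big).
\]
Markov $p$-convexity bounds $\sum_{r,k}\E V_{r,k}^p$ by $\sum_t\E\xi_t^p$. We first show that the large values of $V$ are controlled by the large steps alone.

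\begin{lemma} \label{lem:level}
Let $p>1$ and $\Pi:=\Pi_p(Y)<\infty$. There is $C<\infty$, depending only on $p$ and $\Pi$, such that for every $Z$ and every $\alpha>0$,
\[
\sum_{r\in\Z}\sum_{k=0}^\infty\E\,(V_{r,k}-4\alpha)_+^p\leq C\sum_{t\in\Z}\E\big[\xi_t^p\one_{\{\xi_t>\alpha\}}\big].
\]
\end{lemma}

\begin{proof}
By shifting time and using monotone convergence, it suffices to bound the sum over $r\geq0$. For $t\geq1$ let $\beta_t:=\xi_t\one_{\{\xi_t>\alpha\}}$, and define a queue by
\[
Q_0:=0,\qquad Q_t:=(Q_{t-1}+\beta_t-\alpha)_+ .
\]
We have $Q_t-Q_{t-1}\leq\beta_t-\alpha\one_{\{Q_t>0\}}$, and hence $\alpha\,\#\{t:Q_t>0\}\leq\sum_t\beta_t$. Since $\alpha^{p-1}\beta_t\leq\beta_t^p$, it follows that
\begin{equation} \label{eq:busy}
\sum_{t\geq1}\xi_t^p\one_{\{Q_{t-1}>0\}}\leq\alpha^p\,\#\{t:Q_t>0\}+\sum_{t\geq1}\beta_t^p\leq2\sum_{t\geq1}\beta_t^p .
\end{equation}

For $r,k\geq0$, let $\zeta(r)\leq\infty$ be the first time $t\geq r$ with $Q_t=0$, and put
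\[
R_{r,k}:=Z_{\min(r+2^k,\zeta(r))},\qquad U_{r,k}:=2^{-k}Q_{r+2^k}\one_{\{\zeta(r)<r+2^k\}} .
\]
Always $\xi_t\leq\alpha+\beta_t\leq2\alpha+Q_t-Q_{t-1}$. Summing this over $\zeta(r)<t\leq r+2^k$ gives
\[
2^{-k}d(Z_{r+2^k},R_{r,k})\leq2\alpha+U_{r,k}.
\]
Define $\tilde R_{r,k}$ and $\tilde U_{r,k}$ in the same way from $\tilde Z(r)$. Then $\tilde U_{r,k}$ has the law of $U_{r,k}$, and
\begin{equation} \label{eq:split}
(V_{r,k}-4\alpha)_+\leq U_{r,k}+\tilde U_{r,k}+2^{-k}d(R_{r,k},\tilde R_{r,k}).
\end{equation}

\underline{The terms $U_{r,k}$}. Let $\beta_t^*:=\max_{1\leq n\leq t}(\beta_{t-n+1}+\dots+\beta_t)/n$. Fix $t$ with $Q_t>0$, and let $t-n$ be the last zero of $Q$ before $t$. Then $Q_t\leq n\beta_t^*$, and $U_{t-2^k,k}$ vanishes unless $2^k\geq n$. Hence $\sum_{k:2^k\leq t}U_{t-2^k,k}^p\leq2(\beta_t^*)^p$. The Hardy--Littlewood maximal inequality in $\ell^p$ gives
\begin{equation} \label{eq:U}
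\sum_{r,k\geq0}U_{r,k}^p\leq C_p\sum_{t\geq1}\beta_t^p .
\end{equation}

\underline{The stopped terms}. For $j\geq1$, let $\Omega_j$ be the event $\{Q_{j-1}=0<Q_j\}$ that a busy period begins at time $j$. Define
\[
Z^j_t:=\begin{cases}Z_{\min(t,\zeta(j))}&\text{if $t\geq j$ and $\Omega_j$ occurs,}\\ Z_j&\text{otherwise.}\end{cases}
\]
This process is a function of a Markov chain. For $t\geq j$, take the state to consist of $t$, $\omega_t$, $Q_t$, $Z_t^j$, and the indicator of $\Omega_j\cap\{\zeta(j)>t\}$. The next state is determined by the present one and $\omega_{t+1}$. For $t<j$, take the state at time $j$ with its first coordinate replaced by $t$. For $r\geq j$, the forked process $\tilde Z^j(r)$ is obtained by applying the same construction to the original chain forked at time $r$.

If $Q_r=0$, then $R_{r,k}=\tilde R_{r,k}=Z_r$. If $Q_r>0$ and the current busy period began at time $j\leq r$, then $R_{r,k}=Z^j_{r+2^k}$ and $\tilde R_{r,k}=\tilde Z^j_{r+2^k}(r)$. Apply Markov $p$-convexity to each $Z^j$ and sum over $j$:
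\[
\sum_{r,k\geq0}\frac{\E\,d(R_{r,k},\tilde R_{r,k})^p}{2^{kp}}\leq\Pi^p\sum_{j\geq1}\sum_{t\in\Z}\E\,d(Z^j_{t-1},Z^j_t)^p=\Pi^p\sum_{t\geq1}\E\big[\xi_t^p\one_{\{Q_{t-1}>0\}}\big]\overset{\eqref{eq:busy}}{\leq}2\Pi^p\sum_{t\geq1}\E\beta_t^p .
\]
Together with \eqref{eq:split} and \eqref{eq:U}, this proves the lemma with $C=3^{p-1}(2C_p+2\Pi^p)$.
\end{proof}

\begin{theorem} \label{thm:raise}
Every Markov $p$-convex metric space is Markov $q$-convex for all $q>p$. In particular, $\RCD(0,N)$ spaces are Markov $q$-convex for all $q\geq2$.
\end{theorem}

\begin{proof}
We may assume that the space has two distinct points. Consider the chain that sits at the first point through time $0$, moves to the second at time $1$ with probability $\frac12$, and then stays put. The left side of the inequality in Definition \ref{def:markov} is a positive multiple of $\sum_k2^{k(1-p)}$, and the right side is finite. Thus $p>1$, and Lemma \ref{lem:level} applies.

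For $v\geq0$,
\[
\int_0^\infty(v-4\alpha)_+^p\,\alpha^{q-p-1}d\alpha=c_{p,q}\,v^q\qquad\text{and}\qquad\int_0^\infty v^p\one_{\{v>\alpha\}}\,\alpha^{q-p-1}d\alpha=\frac{v^q}{q-p},
\]
where $0<c_{p,q}<\infty$. Integrating Lemma \ref{lem:level} against $\alpha^{q-p-1}d\alpha$ therefore gives
\[
\sum_{r\in\Z}\sum_{k=0}^\infty\E V_{r,k}^q\leq\frac{C}{(q-p)c_{p,q}}\sum_{t\in\Z}\E\xi_t^q .
\]
This is Markov $q$-convexity. The last assertion follows from Theorem \ref{thm:markov}.
\end{proof}

\end{document}
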